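\documentclass[a4paper,10pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\rho}{\varrho}

\begin{document}
\title[Limits of regularity]{The limits of regularity for the parabolic\\ $p$-Laplacian system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spatial gradient of solutions to the parabolic $p$-Laplacian system
\[
 \partial_t u-\Div\big(|Du|^{p-2}Du\big)=0,\qquad p>2,
\]
is H\"older continuous in the interior, and for a single equation the time derivative is bounded. We show that for systems the time derivative can blow up in finite time from smooth data. This happens for every $p>2$ in large dimensions, and in every dimension $n\ge2$ for large $p$. For fixed $p$, the best H\"older exponent of the gradient is at most $C\exp(-c\,n^{1/3})$. In the positive direction we prove $L^q$-estimates for $\partial_tu$ up to the lateral boundary, in a range of $q$ which is optimal up to an absolute factor. In two space dimensions they yield the H\"older continuity of $Du$ up to the lateral boundary for all $p>2$ and all smooth Dirichlet data.
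\end{abstract}

\maketitle

\section{Introduction}

Solutions to problems of $p$-Laplacian type are in general not smooth, and a central task of the theory is to find out how regular they are. For the elliptic system Uhlenbeck \cite{U} proved that the gradient is H\"older continuous in the interior. The corresponding theorem for the parabolic system
\begin{equation}\label{sys}
 \partial_t u-\Div\big(|Du|^{p-2}Du\big)=0,\qquad u\colon\Omega\times(0,T)\to\R^N,\quad\Omega\subset\R^n,
\end{equation}
is due to DiBenedetto \& Friedman \cite{DF}; see \cite{BDGLS} for a recent quantitative version. The H\"older exponent comes out of a De Giorgi type iteration, and the proof does not show whether its dependence on the dimension is real.

For a single equation much more is known. Lee, Lian, Yun \& Zhang \cite{LLYZ} proved that $\partial_tu$ is locally bounded if $N=1$ and $p>2$. Each time slice then solves an elliptic equation with bounded right-hand side. In the plane this gives the exponent $1/(p-1)$, by Ara\'ujo, Teixeira \& Urbano \cite{ATU}. The argument rests on the maximum principle. For systems there are $L^2$-based estimates of $\partial_tu$, see Frehse \& Schwarzacher \cite{FS}, but to our knowledge it was not known whether $\partial_tu$ is bounded. The irregular $p$-harmonic maps of Balci, Behn, Diening \& Storn \cite{BBDS} are stationary and do not bear on this question.

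At the lateral boundary the gap between equations and systems is wider still. H\"older continuity of $Du$ was proved for equations by Lieberman \cite{L}, and for systems with zero boundary values by Chen \& DiBenedetto \cite{CD}. For systems with general data B\"ogelein \cite{B} showed that $Du$ is bounded and that $u$ is $\frac12$-H\"older continuous in time. The continuity of $Du$ up to the boundary is recorded as an open problem in \cite{BDLS,S}.

One might expect the theorem of \cite{B} to be a first step towards the scalar picture. Our main result shows that this picture is false for systems. Among the H\"older classes that do not depend on the dimension, the one in \cite{B} is the best possible. A simplified version is the following.

\begin{theorem}\label{thm:intro}
Let $p>2$ and $\gamma>0$. For all sufficiently large $n=N$ there are smooth Cauchy-Dirichlet data on $B_1\times(0,2)$ with the following property. The solution of \eqref{sys} is real analytic with $Du\ne0$ for $0<t<1$, while
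\[
 u(x,1)=|x|^{\alpha}x\quad\mbox{with }0<\alpha<\gamma,
 \qquad\mbox{and}\qquad
 \partial_tu\mbox{ is unbounded near }(0,1).
\]
The same holds in each fixed dimension $n=N\ge2$ if $p$ is sufficiently large.
\end{theorem}

The exponent $\alpha$ is very small. It decays at least like $\exp(-c\,n^{1/3})$ for fixed $p$, and at least like $p^{-n/2}$ for fixed $n$; see Theorem \ref{thm:main}. The solutions are self-similar, with an exponent that is determined by a nonlinear eigenvalue problem. Solutions of this kind were found for the porous medium equation by Aronson \& Graveleau \cite{AG} and for the scalar $p$-Laplacian by Gil \& V\'azquez \cite{GV}, and we take the idea of shooting in a phase plane from these works. What is new here is the vectorial mechanism and the estimate of the exponent. By \cite{LLYZ} no scalar solution can behave in this way.

Our second aim is to determine how much time regularity survives. We prove that $\partial_tu\in L^\infty_tL^q_x$ up to the lateral boundary for $q$ in an explicit range, and the singular solutions show that this range has the correct size. The range always contains exponents $q>2$. This allows us to solve the boundary problem left open in \cite{B} for $n=2$. We do not solve it for $n\ge3$. The singularities constructed here lie in the interior, and the gradient remains continuous at them.

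\section{Statement of the results}

Throughout the paper $n\ge2$ and $p>2$. For a bounded smooth domain $\Omega\subset\R^n$ and $\Omega_T=\Omega\times(0,T)$ we consider the Cauchy-Dirichlet problem
\begin{equation}\label{CD}
 \left\{\begin{array}{cl}
 \partial_tu-\Div\big(|Du|^{p-2}Du\big)=0&\mbox{in }\Omega_T,\\[3pt]
 u=g&\mbox{on }\partial\Omega\times(0,T)\cup\overline\Omega\times\{0\},
 \end{array}\right.
\end{equation}
with $g\in C^\infty(\overline{\Omega_T},\R^N)$. It has a unique weak solution
\[
 u\in C^0\big([0,T];L^2(\Omega,\R^N)\big)\cap L^p\big(0,T;W^{1,p}(\Omega,\R^N)\big).
\]
The relevant parameter turns out to be
\[
 \Lambda:=n(p-2)^2 .
\]

\begin{theorem}\label{thm:main}
There are absolute constants $c,C,\Lambda_o>0$ such that the following holds whenever $\Lambda\ge\Lambda_o$. There exist an exponent $\alpha>0$ with $(p-1)\alpha\le\frac12$ and
\begin{equation}\label{alpha}
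 \alpha\le
 \begin{cases}
 C\exp\big(-c\,\Lambda^{1/3}\big)&\mbox{if }p-2\le n,\\[3pt]
 C\min\big\{e^{-cn},(3n/p)^{n/2}\big\}&\mbox{if }p-2>n\ge3,\\[3pt]
 C/(p\log p)&\mbox{if }n=2,
 \end{cases}
\end{equation}
and a solution $u\in C^0(\R^n\times(-\infty,0],\R^n)$ of \eqref{sys} with continuous $Du$, such that:
\begin{enumerate}
\item[(i)] $u$ is real analytic and $Du\neq0$ in $\R^n\times(-\infty,0)$;
\item[(ii)] $u(x,0)=|x|^\alpha x$;
\item[(iii)] near the origin, $u$ is not H\"older continuous in time with any exponent larger than $\frac{1+\alpha}{2-(p-2)\alpha}$;
\item[(iv)] $\|\partial_tu(\cdot,t)\|_{L^q(B_r)}\to\infty$ as $t\uparrow0$, for all $r>0$ and all $q>\frac{n}{1-(p-1)\alpha}$.
\end{enumerate}
Moreover, $u$ agrees on $B_1\times[-1,0]$ with the solution of a problem \eqref{CD} with smooth data, posed on $B_1\times(-1,1)$.
\end{theorem}

The bounds \eqref{alpha} force $(p-1)\alpha\to0$ as $\Lambda\to\infty$. Hence Theorem \ref{thm:intro} follows, and the time exponent in (iii) tends to $\frac12$. Adding dummy variables and zero components gives examples for general $n$ and $N$, with $n$ replaced by $\min\{n,N\}$ in the hypothesis and in the conclusions. Next we state the positive counterpart.

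\begin{theorem}\label{thm:time}
Let $u$ solve \eqref{CD}, where $n$ and $N$ are arbitrary, and let
\[
 2\le q<q_p:=\frac{2p}{p-2\sqrt{p-1}}\,.
\]
Then $\partial_tu\in L^\infty\big(\epsilon,T;L^q(\Omega,\R^N)\big)$ for every $\epsilon\in(0,T)$.
\end{theorem}

\begin{corollary}\label{cor:q}
Let $q_*(p)$ be the supremum of all $q$ for which the conclusion of Theorem \ref{thm:time} holds for all $n,N,\Omega$ and $g$. Then, with an absolute constant $C$,
\[
 2\Big(\frac p{p-2}\Big)^2\le q_*(p)\le C\Big(\frac p{p-2}\Big)^2,
 \qquad\mbox{and}\qquad \lim_{p\to\infty}q_*(p)=2 .
\]
\end{corollary}

\begin{remark}
Some lower bound on $\Lambda$ is necessary in Theorem \ref{thm:main}. Indeed, $q_p\ge16/(p-2)^2$, so by Theorem \ref{thm:time} a solution of \eqref{CD} can satisfy (iv) only if $(p-1)\alpha\ge1-\Lambda/16$.
\end{remark}

\begin{theorem}\label{thm:plane}
Let $n=2$, let $N\ge1$ and $p>2$ be arbitrary, and let $u$ solve \eqref{CD}. Then $Du$ is H\"older continuous on $\overline\Omega\times[\epsilon,T]$ for every $\epsilon\in(0,T)$.
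\end{theorem}

We briefly describe the strategy. The singular solutions have the form $u=v(|x|,t)\,x$. For such maps $|Du|^2$ contains the term $(n-1)v^2$, so the diffusivity depends on $v$ itself and not only on its derivative. This has no analogue for a single equation. The function $v$ is negative on a ball which shrinks to a point, and positive outside. Heuristically, the front between the two regions moves more slowly than the speed at which the outer values are transported inwards. The outer values therefore feel the front only through an exponentially small tail, and they hardly decay while the ball collapses.

In the proof we study the logarithmic slope $y$ of the profile beyond its zero. It descends from $+\infty$, and we need an exponent $\alpha$ for which it converges to $\alpha$. For very small $\alpha$ the descent stops too early. It thus suffices to find one exponent, of the size \eqref{alpha}, for which $y$ falls below $\alpha$. For this we distinguish a \emph{steep regime}, where we use an explicit barrier, from a \emph{flat regime}, where the equation is almost linear.

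\section{Notation and auxiliary tools}

\subsection{Notation}
We write $B_r(x)$ for the open ball, $B_r=B_r(0)$, and $B_r^+(x)=B_r(x)\cap\{x_n>0\}$. Matrices carry the Euclidean norm. We abbreviate
\[
 \sigma:=p-2,\qquad k:=n-1,\qquad d:=n+p-2,
\]
and
\[
 b(\xi):=|\xi|^{p-2}\xi,\qquad V(\xi):=|\xi|^{\frac{p-2}2}\xi,\qquad \Psi(t):=t-1-\log t .
\]
For $0<t\le1$ we have $\frac12(1-t)^2\le\Psi(t)\le\frac12\log^2t$. In Sections \ref{sec:steep}--\ref{sec:end} the letters $c$ and $C$ denote positive absolute constants. Elsewhere they may depend on the data.

\subsection{Algebraic inequalities}We use the standard relations
\begin{equation}\label{V}
 \langle b(\xi)-b(\eta),\xi-\eta\rangle\approx|V(\xi)-V(\eta)|^2\approx(|\xi|+|\eta|)^{p-2}|\xi-\eta|^2\ge|\xi-\eta|^p,
\end{equation}
with constants depending on $p$. The next lemma is a familiar criterion for $L^q$-dissipativity, cf. \cite{CM}.

\begin{lemma}\label{lem:angle}
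Let $2\le q<q_p$. Let $A$ and $B$ be symmetric operators on a Euclidean space, with spectra in $[1,p-1]$ and $[1,q-1]$ respectively. Then $\langle A\zeta,B\zeta\rangle\ge c(p,q)|\zeta|^2$ for all $\zeta$, where $c(p,q)>0$.
\end{lemma}

\begin{proof}
We have $|\frac2pA\zeta-\zeta|\le(1-\frac2p)|\zeta|$. Hence the angle between $A\zeta$ and $\zeta$ is at most $\arcsin(1-\frac2p)$. Likewise, the angle between $B\zeta$ and $\zeta$ is at most $\arcsin(1-\frac2q)$. The condition $q<q_p$ means $(1-\frac2p)^2+(1-\frac2q)^2<1$, so the two bounds add up to less than $\pi/2$. Finally, $|A\zeta|\ge|\zeta|$ and $|B\zeta|\ge|\zeta|$.
\end{proof}

\subsection{Known regularity results}
Bounded weak solutions of \eqref{sys} in $\Omega\times(0,T]$ have a locally H\"older continuous gradient; see \cite{DF} and \cite[Theorem 1.1]{BDGLS}. By Schauder theory they are therefore smooth near every point where $Du\ne0$. We also need the main result of \cite{B}.

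\begin{theorem}[{\cite[Theorem 1.1]{B}}]\label{thm:B}
Let $u$ solve \eqref{CD} and let $\epsilon\in(0,T)$. Then $u$ and $Du$ are bounded on $\Omega\times(\epsilon,T)$, and $u$ is $\frac12$-H\"older continuous in time there.
\end{theorem}

\section{Construction of the singular solutions}

\subsection{Transformation to a planar system}
For $0<\alpha\le\alpha_1:=\min\{1,1/\sigma\}$ we set $\beta:=1/(2-\sigma\alpha)$ and look for a solution of the form
\begin{equation}\label{ansatz}
 u(x,t)=(-t)^{\alpha\beta}f(s)\,x,\qquad s=\log\frac{|x|}{(-t)^\beta},\quad t<0 .
\end{equation}
A dot denotes the derivative with respect to $s$. For a map $u=v(r)x$ with $r=|x|$, and $a=|Du|^\sigma$, we have
\[
 |Du|^2=(v+rv_r)^2+kv^2,\qquad
 \Div(aDu)=\big[(a(v+rv_r))_r+kav_r\big]\frac xr\,.
\]
Therefore \eqref{ansatz} solves \eqref{sys} for $x\neq0$ if and only if
\begin{equation}\label{ode}
 \frac{d}{ds}\big[\rho^\sigma(f+\dot f)\big]+k\rho^\sigma\dot f=\beta e^{2s}(\dot f-\alpha f),
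 \qquad\rho^2:=(f+\dot f)^2+kf^2 .
\end{equation}
Where $\rho>0$, the coefficient of $\ddot f$ is positive and \eqref{ode} is a regular analytic equation. We introduce
\[
 y:=\frac{\dot f}f,\qquad X:=\beta e^{2s}\rho^{-\sigma},\qquad Y:=\beta e^{2s}|f|^{-\sigma}=XM^{\sigma/2},
\]
together with
\begin{align*}
 M&:=(1+y)^2+k,& F&:=X(y-\alpha)-y\big(d+(p-1)y\big),\\
 H&:=(p-1)(1+y)^2+k,& G&:=X(1+y)(y-\alpha)-ky^2 .
\end{align*}
Where $f\ne0$, we divide \eqref{ode} by $\rho^\sigma f$ and find that it is equivalent to
\begin{equation}\label{yY}
 \dot y=\frac MH\,F,\qquad \dot Y=(2-\sigma y)\,Y .
\end{equation}
Since $yH+(1+y)F=G$, the second equation can be replaced by
\begin{equation}\label{X}
 \dot X=X\Big(2-\frac{\sigma G}H\Big).
\end{equation}
We record two consequences. First, $|(1+y)(y-\alpha)|/H$ is bounded, so
\begin{equation}\label{Xlow}
 \dot X\ge X(2-C_1X),\qquad C_1=C_1(n,p).
\end{equation}
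Second,
\begin{equation}\label{null}
 \dot F=X(2-\sigma y)(y-\alpha)\qquad\mbox{at points where }F=0 .
\end{equation}

\begin{lemma}\label{lem:inner}
For $\alpha\in(0,\alpha_1]$ there is a solution $f$ of \eqref{ode}, depending continuously on $\alpha$, which near $s=-\infty$ is an analytic function of $e^{2s}$ with $f(-\infty)=-1$. It has a first zero $s_o$, and $\dot f(s_o)>0$. Moreover, $X\ge c_o(n,p)>0$ for $s\ge s_o$, as long as the solution exists with $\rho>0$.
\end{lemma}

\begin{proof}
The point $(y,X)=(0,0)$ is a saddle of the analytic system given by \eqref{yY}$_1$ and \eqref{X}. The eigenvalues are $-n$ and $2$, and the unstable direction is $y=-\frac{n\alpha}{(n+2)d}X$. On the branch of the unstable manifold with $X>0$, the pair $(y,X)$ is an analytic function of $e^{2s}$ which depends continuously on $\alpha$. We put $f:=-\exp\int_{-\infty}^sy$ and translate $s$ so that $Y=\beta e^{2s}|f|^{-\sigma}$. Then $f$ solves \eqref{ode}.

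Initially $y<0$ and $F<0$. By \eqref{null} we have $\dot F<0$ at any zero of $F$ with $y<0$. Hence $F$ stays negative and $y$ decreases. If $y$ remained bounded, the solution would exist for all $s$ with $Y\to\infty$. This would give $F\to-\infty$, a contradiction. So $y\to-\infty$, and this happens at a finite time $s_o$, because $\dot y\le-cy^2$ for large negative $y$.

When $y=-1$ we have $0>F=k-(1+\alpha)X$, so $X>\frac12$. By \eqref{Xlow}, from then on $X\ge c_o:=\min\{\frac12,2/C_1\}$. For $y\le-1$ we also have $G\ge-ky^2$, and hence $\dot X\le CX$. Thus $\rho$ stays between two positive constants as $s\uparrow s_o$, while $|f|=\rho/\sqrt M\to0$. Consequently $f$ extends through $s_o$, with $f(s_o)=0<\dot f(s_o)$.
\end{proof}

\subsection{The shooting argument}
As $s\downarrow s_o$ we have $y\to+\infty$ while $X$ stays bounded, so that $F<0$. The \emph{descent} is the maximal interval $(s_o,s_1)$ on which $y>\alpha$ and $F<0$. During the descent $y$ decreases, $X\ge c_o$, and $Y$ grows at most exponentially. In particular, the solution extends beyond $s_1$ if $s_1<\infty$. We say that $\alpha$ \emph{undershoots} if $s_1<\infty$ and $y(s_1)=\alpha$.

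\begin{proposition}\label{prop:shoot}
If $\alpha_o\in(0,\alpha_1]$ undershoots, then there is $\alpha\in(0,\alpha_o)$ for which $s_1=\infty$ and $0<y-\alpha\le Ce^{-cs}$ for large $s$.
\end{proposition}

\begin{proof}
We first show that small exponents do not undershoot. Suppose that the descent reaches $y=\alpha_1$ at time $\bar s$. For the rest of the descent we have $\dot Y\ge Y$, and thus $\dot X\ge X$ because $M$ decreases. We also have $\dot y\ge-(d+p)y$. Define $\tau$ by $c_oe^\tau=2(d+p)$, and let $2\alpha\le\alpha_1e^{-(d+p)\tau}$. Then $y$ cannot reach $\alpha$ before the time $\bar s+\tau$. If the descent lasted until then, we would have $y\ge2\alpha$ and $F\ge y(\frac12X-d-p+1)>0$ at that time, which is impossible.

Hence the infimum $\alpha$ of the undershooting exponents is positive. Undershooting is an open condition, because $F<0$ on the line $y=\alpha$. So $\alpha<\alpha_o$, and $\alpha$ itself does not undershoot, but it is a limit of exponents that do. We now examine the descent for this $\alpha$.

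Suppose that $s_1<\infty$. Then $F(s_1)=0$ and $y(s_1)>\alpha$. Moreover $y(s_1)\ne2/\sigma$, since an equilibrium cannot be reached in finite time. By \eqref{null}, $F$ changes sign transversally at $s_1$. The same then happens for all nearby exponents, so they do not undershoot. This is a contradiction.

Thus $s_1=\infty$, and $y$ decreases to a limit $y_\infty\ge\alpha$. If $y_\infty>2/\sigma$, then $Y\to0$, contrary to $X\ge c_o$.

If $y_\infty=2/\sigma$, then $Y$ decreases to a positive limit, and the orbit converges to an equilibrium of \eqref{yY}. There $\partial_Y\dot Y=0$, $\partial_y\dot Y<0$ and $\partial_Y\dot y>0$, so the Jacobian has positive determinant. Non-real eigenvalues would force the orbit to rotate around the equilibrium, and positive eigenvalues would prevent it from converging. Hence both eigenvalues are negative. Then the orbits for nearby exponents are trapped near the equilibrium and do not undershoot. This is again a contradiction.

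Therefore $y_\infty<2/\sigma$, and $X$ grows exponentially. The inequality $F<0$ now gives $0<y-\alpha\le C/X\le Ce^{-cs}$.
\end{proof}

\subsection{The steep regime}\label{sec:steep}
From now on we assume $\Lambda\ge1$, and we set
\[
 y_1:=200\max\big\{1,(n/\sigma)^{1/3}\big\},\qquad X_1:=k+2y_1-\frac k{2y_1}\,.
\]
Then
\begin{equation}\label{y1}
 y_1\ge200,\qquad\sigma y_1\ge200,\qquad\sigma y_1^3\ge200k,\qquad\sigma y_1^2\le200^2d .
\end{equation}

\begin{lemma}\label{lem:steep}
Let $\alpha\le\min\{\frac1{64},\frac1\sigma\}$. Then the descent reaches $y=y_1$, and at that time $X\le X_1$.
\end{lemma}

\begin{proof}
Let $\theta:=\min\{2,p-1\}$. For $y\ge y_1$ we define
\[
 \overline X(y):=k+\theta y-\frac k{2y},\qquad w:=\theta y^2+\frac k2,
\]
so that $\overline X{}'=w/y^2$. Near $s_o$ the orbit lies in the region $X<\overline X(y)$. In this region $F\le y(\overline X-d-(p-1)y)\le-k/2$. It thus suffices to show that $\dot X-\overline X{}'\dot y<0$ on the curve $X=\overline X(y)$.

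On this curve we have $k/2\le X\le2w$ and $H\le2(p-1)w$. Moreover,
\begin{align*}
 G&=yw+\theta y^2-\tfrac k2-\alpha X(1+y)\ \ge\ yw\big(1-\tfrac1y-4\alpha\big)\ \ge\ 0.93\,yw,\\
 -F&=(p-1-\theta)y^2+(p-1)y+\tfrac k2+\alpha X\ \le\ (p-1-\theta)y^2+py+k .
\end{align*}
Since $M\le1.02\,y^2+k$ and $yX\ge\theta(y^2+k)$, we have $M\le1.02\,yX/\theta$. The factor $p-1-\theta$ vanishes unless $\theta=2$, and it is at most $\sigma$. Hence
\[
 (p-1-\theta)M\le0.51\,\sigma yX,\qquad \frac{pM}y\le2pX,\qquad\frac{kM}{y^2}\le\Big(3+\frac{2k}{y^2}\Big)X .
\]
Using \eqref{yY} and \eqref{X} we conclude that
\[
 \frac H{wX}\big(\dot X-\overline X{}'\dot y\big)
 =\frac{2H}w-\frac{\sigma G}w-\frac{MF}{y^2X}
 \le6p+\frac{2k}{y^2}-0.4\,\sigma y .
\]
By \eqref{y1} we have $6p=12+6\sigma\le0.09\,\sigma y$ and $2k/y^2\le0.01\,\sigma y$. So the right-hand side is negative.
\end{proof}

\subsection{The flat regime}\label{sec:flat}
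For $y\ge0$ we have $M\ge n$, and therefore
\begin{equation}\label{m}
 \frac HM\le\frac dn\,m(y),\qquad m(y):=1+\frac\sigma d(2y+y^2).
\end{equation}
By \eqref{y1}, both $m(y_1)$ and $\int_0^{y_1}(m-1)\,dy/y$ are bounded by an absolute constant.

\begin{lemma}\label{lem:flat}
There is an absolute constant $C_*$ with the following property. Suppose that at some time $s_*$ of the descent we have $y=y_*\le y_1$ and $X\le X_*$, where $k(1-\frac1{2y_1})\le X_*<d$. Let $3\le I\le\frac n2\Psi(X_*/d)$. If
\[
 C_*\frac{y_*}{\sqrt n}\,e^{-I}\le\alpha\le\min\Big\{\frac1{64},\frac1\sigma,\frac1I\Big\},
\]
then $\alpha$ undershoots.
\end{lemma}

\begin{proof}
For $\alpha\le y\le y_1$ and $X\ge X_*$ we have
\[
 \frac Gk\ge y\Big(1-\frac{1+y}{2y_1}\Big)-\alpha(1+y)\ge\frac y8-\alpha .
\]
So $G\ge0$ if $y\ge8\alpha$, and otherwise $G\ge-ky^2\ge-64k\alpha^2$. Since $H\ge k$ and $\sigma\alpha\le1$, equation \eqref{X} yields $\dot X\le\mu X$ with $\mu:=2+64\alpha\le3$. Consequently, for the rest of the descent,
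\[
 X\le\widehat X(s):=X_*e^{\mu(s-s_*)} .
\]
Let $s^*$ be the time at which $\widehat X=d$. For $s\le s^*$ and $y\ge\alpha$ we have $F\le-(d-\widehat X)y-\alpha\widehat X<0$. Suppose that $\alpha$ does not undershoot. Then the descent lasts at least until $s^*$, and by \eqref{m}
\begin{equation}\label{flat}
 m(y)\,\dot y\le-n\Big(1-\frac{\widehat X}d\Big)y-n\alpha\frac{\widehat X}d\qquad\mbox{on }[s_*,s^*].
\end{equation}

From $n\Psi(X_*/d)\ge6$ we obtain $\log(d/X_*)\ge3/\sqrt n$. Hence $s':=s^*-n^{-1/2}$ satisfies $s'\ge s_*$. On $[s',s^*]$ we have $\widehat X\ge e^{-3}d$, so the last term in \eqref{flat} gives
\[
 y(s')\ge c\sqrt n\,\alpha .
\]
On $[s_*,s']$ we drop the last term, divide by $y$ and integrate. Since
\[
 n\int_{s_*}^{s^*}\Big(1-\frac{\widehat X}d\Big)ds=\frac n\mu\Psi\Big(\frac{X_*}d\Big)\ge\frac{2I}\mu\ge I-32,
 \qquad
 n\int_{s'}^{s^*}\Big(1-\frac{\widehat X}d\Big)ds\le\frac32,
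\]
we find $y(s')\le Cy_*e^{-I}$. The two bounds for $y(s')$ contradict the assumption on $\alpha$ if $C_*$ is large enough.
\end{proof}

For $n=2$ the two lemmas only lead to $\alpha\le C/p$, which does not suffice for the blow-up of $\partial_tu$. We therefore insert an intermediate step.

\begin{lemma}\label{lem:two}
There is an absolute constant $K$ with the following property. If $n=2$, $p$ is larger than an absolute constant, and $8\alpha\le1/p$, then the descent reaches $y=K/p$, and at that time $X\le Cp/\log p$.
\end{lemma}

\begin{proof}
Here $d=p$, $y_1=200$ and $X_1\le401$. We start at the point provided by Lemma \ref{lem:steep}. We follow the orbit as long as $y\ge K/p$ and $X\le p/2$, where $K\ge1$ will be fixed below. In this region $F\le-(p-X)y<0$ and $c\le\sigma/H\le1$. Moreover, $G\ge\frac12Xy-y^2$ and $cp\le H/M\le\frac p2(1+y)^2$. Hence, with an absolute constant $c_2>0$,
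\[
 \frac{\dot X}X\le2-c_2Xy+y^2,\qquad
 -C\le\frac{\dot y}y\le-\frac{2(1-X/p)}{(1+y)^2}\le\min\Big\{-c,\,-2+4y+\frac{2X}p\Big\}.
\]
In particular $\int y\,ds\le C$. If $K\ge4/c_2$, then $W:=Xy$ satisfies
\[
 \frac{\dot W}W\le-c_2W+Cy+\frac{2W}{py}\le-\frac{c_2}2W+Cy .
\]
Thus $W\le C'$ with an absolute constant $C'$. We also require $K\ge4C'$. Then $X\le p/4$, so the orbit leaves the region through $y=K/p$. Because $\dot y\ge-Cy$, this takes at least the time $c\log p$. The function $\widetilde W:=W\exp(-C\int y\,ds)$ is comparable to $W$ and satisfies $\frac d{ds}(1/\widetilde W)\ge c_2/2$. Hence $W\le C/\log p$ at the exit time.
\end{proof}

\subsection{Concluding the proof}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: An undershooting exponent.} We apply Lemma \ref{lem:flat} in three cases. In each of them we take $\alpha_o:=C_*y_*n^{-1/2}e^{-I}$.

Let $\sigma\le n$. Then $n/y_1^2=200^{-2}\Lambda^{1/3}$. For large $\Lambda$ this gives
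\[
 d-X_1\ge\frac n{4y_1}-2y_1\ge\frac n{8y_1}\,.
\]
As $d\le2n$, it follows that $\frac n2\Psi(X_1/d)\ge cn/y_1^2$. By Lemma \ref{lem:steep} we may choose $(y_*,X_*)=(y_1,X_1)$ and $I=c\Lambda^{1/3}$. Since $y_1/\sqrt n=200\Lambda^{-1/6}$, we obtain $\alpha_o\le C\exp(-c\Lambda^{1/3})$. Note also that $\sigma\le\Lambda^{1/3}$.

Let $\sigma>n\ge3$. Then $\sigma\ge\Lambda^{1/3}$ is large, $y_1=200$, and $X_1\le n+400\le\frac34d$. We choose $(y_*,X_*)=(y_1,X_1)$ and $I=\frac n2\Psi(X_1/d)$. Then
\[
 e^{-I}\le e^{-cn},\qquad e^{-I}\le\Big(\frac{e(n+400)}p\Big)^{n/2}\le e^{200}\Big(\frac{3n}p\Big)^{n/2}.
\]
If $\sigma\le n^4$, the first bound gives $\sigma e^{-I}\le\sigma\exp(-c\sigma^{1/4})$. If $\sigma>n^4$, the second gives $\sigma e^{-I}\le C\sigma^{-1/8}$.

Let $n=2$. By Lemma \ref{lem:two} we may choose $y_*=K/p$ and $X_*=Cp/\log p$. Then $I=\Psi(X_*/p)\ge\log\log p-C$ and $\alpha_o\le C/(p\log p)$. In particular, $8\alpha_o\le1/p$ for large $p$.

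In all three cases $I\to\infty$, $I\alpha_o\to0$ and $(p-1)\alpha_o\to0$ uniformly as $\Lambda\to\infty$. So the hypotheses of the lemmas hold if $\Lambda_o$ is large enough, and $\alpha_o$ undershoots. Proposition \ref{prop:shoot} now provides an exponent $\alpha<\alpha_o$, which satisfies \eqref{alpha} and $(p-1)\alpha\le\frac12$.

\emph{Step 2: Properties of the solution.} For this $\alpha$ the profile $f$ is defined on $\R$ with $\rho>0$, and near $-\infty$ it is analytic in $e^{2s}$. Thus \eqref{ansatz} defines a solution which satisfies (i). Since $y-\alpha$ decays exponentially, there is $\kappa>0$ such that
\[
 e^{-\alpha s}f\to\kappa,\qquad e^{-\alpha s}\dot f\to\alpha\kappa\qquad\mbox{as }s\to\infty .
\]
In particular, $|Du|$ is bounded by a multiple of $|x|^\alpha+(-t)^{\alpha\beta}$. Therefore $u$ and $Du$ extend continuously to $t=0$, and $u(x,0)=\kappa|x|^\alpha x$. After replacing $u$ by $\kappa^{-1}u(x,\kappa^{-\sigma}t)$ at the end of this step, we obtain (ii). This rescaling does not affect the other properties.

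On the sphere $|x|=e^{s_o}(-t)^\beta$ we have $u(x,t)=0$, while $|u(x,0)|$ is a positive multiple of $(-t)^{\beta(1+\alpha)}$. This proves (iii). Next,
\[
 \partial_tu=\beta(-t)^{\alpha\beta-1}(\dot f-\alpha f)\,x,
\]
and $\dot f-\alpha f\to\alpha$ as $s\to-\infty$. Hence the integral of $|\partial_tu(\cdot,t)|^q$ over $B_{(-t)^\beta}$ is a positive multiple of $(-t)^{\beta[n-q(1-(p-1)\alpha)]}$. This proves (iv).

\emph{Step 3: The data.} On $\partial B_1$ we have $u(x,t)=\chi(t)x$ with a scalar function $\chi$. Since $Du\ne0$ near $\partial B_1\times[-1,0]$, the solution is smooth there up to $t=0$. We extend $\chi$ smoothly to $[-1,1]$ and put
\[
 g(x,t):=u(x,-1)+\big(\chi(t)-\chi(-1)\big)x .
\]
By uniqueness, the solution with these data agrees with $u$ for $t\le0$.
\end{proof}

\section{Proof of the global estimates}

\subsection{The time derivative}
We combine Theorem \ref{thm:B} with two known devices. One is the scaling argument of B\'enilan \& Crandall \cite{BC}. The other is the $L^q$-testing that Ne\v cas \& \v Sver\'ak \cite{NS} used for non-degenerate systems.

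\begin{proof}[Proof of Theorem \ref{thm:time}]
Let $t_o:=\epsilon/2$. For $\lambda\in(1,2)$ we define
\[
 u_\lambda(x,t):=\lambda^{1/\sigma}u\big(x,t_o+\lambda(t-t_o)\big),\qquad t_o\le t<t_o+\frac{T-t_o}\lambda\,,
\]
and we define $g_\lambda$ in the same way. The map $u_\lambda$ is again a solution of \eqref{sys}. We put $\phi:=g_\lambda-g$ and $w:=u_\lambda-u-\phi$. Then $w$ vanishes on the lateral boundary, and by Theorem \ref{thm:B} both $w$ and $Dw$ are bounded. Furthermore,
\[
 |\phi|+|D\phi|+|\partial_t\phi|+|w(\cdot,t_o)|\le C(\lambda-1).
\]
The map $w$ solves
\[
 \partial_tw-\Div\big(aA(Dw+D\phi)\big)=-\partial_t\phi,
\]
where, with $\xi_\tau:=Du+\tau(Du_\lambda-Du)$,
\[
 a:=\int_0^1|\xi_\tau|^{p-2}\,d\tau\le C,\qquad aA:=\int_0^1Db(\xi_\tau)\,d\tau .
\]
We take $A$ to be the identity where $a=0$. Then $A$ is symmetric with spectrum in $[1,p-1]$.

We test with $|w|^{q-2}w$, which is justified by Steklov averaging. The gradient of this function is $|w|^{q-2}BDw$, where $B$ is symmetric with spectrum in $[1,q-1]$. By Lemma \ref{lem:angle}, the principal part contributes at least $c\int a|w|^{q-2}|Dw|^2\,dx$. We absorb the term containing $D\phi$ by Young's inequality and obtain
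\begin{align*}
 \frac d{dt}\int_\Omega|w|^q\,dx
 &\le C\int_\Omega(\lambda-1)^2|w|^{q-2}+(\lambda-1)|w|^{q-1}\,dx\\
 &\le C\int_\Omega|w|^q\,dx+C(\lambda-1)^q .
\end{align*}
Gronwall's inequality gives $\|w(\cdot,t)\|_{L^q}\le C(\lambda-1)$. For $t\ge\epsilon$ and small $h>0$ with $t+h<T$, we choose $\lambda=1+h/(t-t_o)$. Since $u$ is bounded, we find $\|u(\cdot,t+h)-u(\cdot,t)\|_{L^q}\le Ch$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:q}]
The lower bound follows from Theorem \ref{thm:time}, because
\[
 q_p=\frac{2p\,(p+2\sqrt{p-1})}{(p-2)^2}\,.
\]
For the upper bound we apply Theorem \ref{thm:main} with the smallest $n\ge2$ such that $n\sigma^2\ge\Lambda_o$. By (iv),
\[
 q_*(p)\le\frac n{1-(p-1)\alpha}\le2n\le C(1+\sigma^{-2}).
\]
For large $p$ we have $n=2$, and $(p-1)\alpha\to0$ as $p\to\infty$.
\end{proof}

\subsection{H\"older continuity of the gradient in the plane}
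Now let $n=2$. As in \cite{NS}, we treat each time slice as an elliptic problem. We begin with the model situation, where we use Widman's hole-filling technique \cite{W}.

\begin{lemma}\label{lem:half}
Let $h\in W^{1,p}(B_1^+,\R^N)$ solve $\Div b(Dh)=0$, with $h=\zeta x_1$ on $\{x_2=0\}$ for some $\zeta\in\R^N$. Suppose that $|\zeta|+\|Dh\|_{L^p}\le K$. Then
\[
 [Dh]_{C^{0,\gamma}(B_{1/4}^+)}\le C(N,p,K),\qquad\gamma=\gamma(N,p)>0 .
\]
The same estimate holds on $B_{1/4}$ for solutions in $B_1$ with $\|Dh\|_{L^p}\le K$.
\end{lemma}

\begin{proof}
Write $\mathbf V:=V(Dh)$. Difference quotients in the direction $e_j$, together with \eqref{V}, give
\begin{equation}\label{cacc}
 \int\eta^2|\partial_j\mathbf V|^2\,dx\le C\int|D\eta|^2|Dh|^{p-2}|\partial_jh-\zeta_j|^2\,dx .
\end{equation}
This holds for $j=1,2$ and any $\zeta_j\in\R^N$ if the cut-off function $\eta$ is supported in the interior. For $j=1$ and $\zeta_1=\zeta$ it holds for all $\eta\in C_0^\infty(B_1)$.

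On interior discs we choose $(\zeta_1,\zeta_2)$ such that its image under $V$ is the mean value of $\mathbf V$ on the annulus $B_{2r}(x)\setminus B_r(x)$. Then \eqref{V} and Poincar\'e's inequality give
\begin{equation}\label{hole}
 \int_{B^+_r(x)}|D\mathbf V|^2\,dx\le C\int_{B^+_{2r}(x)\setminus B_r(x)}|D\mathbf V|^2\,dx .
\end{equation}

We claim that \eqref{hole} also holds if $x_2=0$. Where $Dh\ne0$ the map $h$ is smooth, and the system can be solved for $\partial_2^2h$. This gives $|\partial_2^2h|\le C|D\partial_1h|$. Hence $|D\mathbf V|\le C|\partial_1\mathbf V|$ almost everywhere. By \eqref{cacc}, $\mathbf V$ belongs to $W^{1,2}(B_r^+)$ for all $r<1$, with a bound depending only on $N,p,K,r$. Let
\[
 \Sigma:=\{V(\xi):\xi e_1=\zeta\},\qquad\delta:=\dist(\mathbf V,\Sigma).
\]
Then $|D\delta|\le|D\mathbf V|$, and by \eqref{V} we have $|Dh|^{p-2}|\partial_1h-\zeta|^2\le C\delta^2$.

As $x_2\downarrow0$, the slices $\mathbf V(\cdot,x_2)$ converge locally in $L^2$ to the trace of $\mathbf V$. By \eqref{V}, the slices $Dh(\cdot,x_2)$ then converge locally in $L^p$. The limit of $\partial_1h$ must be $\zeta$, because $h(\cdot,x_2)\to\zeta x_1$. So $\delta$ has zero trace on $\{x_2=0\}$. Poincar\'e's inequality for $\delta$ on the half annulus, combined with \eqref{cacc}, proves the claim.

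Filling the hole in \eqref{hole} and iterating, we obtain $\int_{B_r^+(x)}|D\mathbf V|^2\,dx\le Cr^{2\gamma'}$ for all $x\in B_{1/3}^+$ and small $r$, with some $\gamma'>0$. By Morrey's lemma $\mathbf V\in C^{0,\gamma'}$, and by \eqref{V} we get $Dh\in C^{0,2\gamma'/p}$. The interior statement only requires the first part of the argument.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Fix $q\in(2,q_p)$. By Theorems \ref{thm:B} and \ref{thm:time}, for almost every $t\in(\epsilon,T)$ the map $v:=u(\cdot,t)$ solves
\[
 \Div b(Dv)=\phi\ \mbox{ in }\Omega,\qquad v=g(\cdot,t)\ \mbox{ on }\partial\Omega,
\]
where $\|Dv\|_{L^\infty}+\|\phi\|_{L^q}\le C$ uniformly in $t$. From now on we suppress $t$ in $g$. Let $x_o\in\Omega$, let $\rho>0$ be small, and set $r:=\rho^{1-\vartheta}$, where $\vartheta\in(0,1)$ will be fixed below.

Suppose first that $\dist(x_o,\partial\Omega)<r$. We choose coordinates in which the nearest boundary point is the origin and, near it, $\Omega=\{x_2>\psi(x_1)\}$ with $\psi(0)=\psi'(0)=0$. We put
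\[
 \Phi(x):=(x_1,x_2+\psi(x_1)),\qquad\tilde v(x):=(v-g)(\Phi(x))+Dg(0)x .
\]
Then $\det D\Phi=1$, and $\tilde v=\partial_1g(0)x_1$ on $\{x_2=0\}$. On $B_{16r}^+$ we have $|D\Phi-\mathbb I|+|D\tilde v-(Dv)\circ\Phi|\le Cr$. Since $Dv$ is bounded and $b$ is locally Lipschitz, it follows that
\[
 \Div b(D\tilde v)=\phi\circ\Phi+\Div R\ \mbox{ in }B^+_{16r},\qquad|R|\le Cr .
\]
Let $h\in\tilde v+W_0^{1,p}(B_{16r}^+,\R^N)$ solve $\Div b(Dh)=0$. We test both systems with $\tilde v-h$ and use \eqref{V} together with the inequalities of H\"older and Poincar\'e. This gives
\[
 r^{-2}\int_{B_{16r}^+}|D\tilde v-Dh|^p\,dx\le Cr^\nu,\qquad\nu:=\Big(1-\frac2q\Big)\frac p{p-1}>0 .
\]
The set $\Phi^{-1}(B_\rho(x_o)\cap\Omega)$ lies in $B_{4r}^+$ and has diameter at most $C\rho$. After rescaling, Lemma \ref{lem:half} shows that the oscillation of $Dh$ on this set is at most $C(\rho/r)^\gamma$. Consequently
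\[
 \inf_\xi\,\rho^{-2}\int_{B_\rho(x_o)\cap\Omega}|Dv-\xi|^p\,dx\le C\Big(\frac\rho r\Big)^{\gamma p}+C\Big(\frac r\rho\Big)^2r^\nu .
\]
If $\dist(x_o,\partial\Omega)\ge r$, the same estimate follows by comparison on $B_r(x_o)$.

For small $\vartheta$ the right-hand side is bounded by a positive power of $\rho$. By Campanato's theorem, $u(\cdot,t)$ is bounded in $C^{1,\gamma_1}(\overline\Omega)$ for some $\gamma_1>0$, uniformly for almost all $t\in(\epsilon,T)$. As $u$ is continuous, this extends to all $t\in[\epsilon,T]$. Finally, interpolation and Theorem \ref{thm:B} give
\[
 \|Du(\cdot,t)-Du(\cdot,\tau)\|_{L^\infty}\le C\|u(\cdot,t)-u(\cdot,\tau)\|_{L^\infty}^{\frac{\gamma_1}{1+\gamma_1}}\le C|t-\tau|^{\frac{\gamma_1}{2+2\gamma_1}} .\qedhere
\]
\end{proof}

\end{document}
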